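\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=30mm]{geometry}
\usepackage[hidelinks]{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Sph}{\mathbb S}
\newcommand{\G}{\mathcal G}
\newcommand{\F}{\mathcal F}
\newcommand{\Scal}{\mathcal S}
\newcommand{\U}{\mathcal U}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\lead}{\operatorname{in}}
\newcommand{\grad}{\operatorname{grad}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Span}{\operatorname{span}}
\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\title[Sharp bounds for Dupin and taut submanifolds]
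{Sharp bounds for the degree and topology of Dupin and taut submanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that a compact connected taut submanifold of dimension $m$
in a Euclidean space has total $\Z_2$-Betti number at most $2^m$, and
that only the torus attains this bound. More precisely, if the shape
operators have at most $g$ distinct eigenvalues, the total Betti
number is at most $2^g$, and equality forces the submanifold to be
diffeomorphic to a product of $g$ spheres. We also show that the
center of the fundamental group has index at most $2^m m!$. In
particular, tori are the only aspherical taut submanifolds. The Betti
number bound comes from a local theorem: a Dupin hypersurface with
$g$ principal curvatures is algebraic of degree at most $2^g$, in
every dimension, and this is optimal. We estimate the Hilbert
function of the variety of tangent spheres by taking leading terms
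along a single normal line. A nilpotent version of the estimate
settles the case of equality.
\end{abstract}
\maketitle

\section{Introduction and main results}

A compact submanifold $M\subset\R^n$ is \emph{taut} if each squared
distance function $L_q=\frac12|\cdot-q|^2$ that is a Morse function on
$M$ has exactly
\[
 \beta(M)=\sum_j b_j(M),\qquad b_j(M)=\dim H_j(M;\Z_2),
\]
critical points. A basic problem of the subject is to decide which
manifolds have taut embeddings. The answer is known in dimension two
and, by Pinkall--Thorbergsson \cite{PT}, in dimension three. There are
partial results in dimension four \cite{Gor}, and restrictions under
additional hypotheses on the homology \cite{Ozawa,Hebda,Th88}. A taut
hypersurface with a constant number $g$ of distinct principal
curvatures has $\beta=2g\le12$ \cite{Th83}. On a general taut
submanifold, however, principal curvatures collide, and this
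conclusion fails. We refer to \cite{Cecil} for a recent survey.

Wiesendorf \cite{W} has shown that tautness is equivalent to the
Dupin condition, and that only finitely many diffeomorphism types of
taut submanifolds occur in each dimension $m$. Building on
Cecil--Chi--Jensen \cite{CCJ}, he bounds the degree of a Dupin
hypersurface by a constant $D(m)$, and deduces a bound $B(m)$ for the
total Betti number. Both constants come from quantifier elimination
and are not explicit. The example of the torus gives $B(m)\ge2^m$
\cite[Proposition~8.1]{W}. We determine both constants, identify the
extremal manifolds, and control the fundamental group.

All manifolds are connected and have no boundary. Let
$f:M^m\to\R^n$, $1\le m<n$, be a smooth immersion with shape operators
$A_\xi$. Let $\G_\nu$ be the subset of the unit normal bundle on which
the number of distinct eigenvalues of $A_\xi$ is locally constant. As
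in \cite{W}, we call $f$ \emph{Dupin} if every local eigenvalue
function $\lambda$ on $\G_\nu$ satisfies
\begin{equation*}\tag{$D_\nu$}\label{eq:D}
 d\lambda(X^h)=0\quad\text{whenever }A_\xi X=\lambda X,
\end{equation*}
where $X^h$ is the horizontal lift for the normal connection. We write
$g$ for the largest number of distinct eigenvalues of any $A_\xi$, and
$d_1,\dots,d_g$ for their multiplicities at a normal vector where this
number is attained. Thus $d_1+\dots+d_g=m$. We do not assume that the
multiplicities are constant or that the normal bundle is flat.

Our first result requires neither compactness nor completeness, and
its bound does not involve the dimension.

\begin{maintheorem}\label{thm:degree}
Let $f:M^m\to\R^n$ be a Dupin immersion.
\begin{enumerate}
\item If $n=m+1$, then $f(M)$ lies in the zero set of an irreducible
real polynomial of degree at most $2^g$.
\item If $f$ is an embedding, of any codimension, then every $L_q$ has
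at most $2^g$ nondegenerate critical points.
\end{enumerate}
\end{maintheorem}

Both bounds are attained for every choice of $d_1,\dots,d_g$
(Section~\ref{sec:examples}). For $g=2$, the first assertion is the
classical fact that the cyclides of Dupin are at most quartic. The
second assertion gives the inequality in our main topological result.

\begin{maintheorem}\label{thm:betti}
Every compact taut submanifold $M^m\subset\R^n$ satisfies
\[
 \beta(M)\le 2^g\le 2^m .
\]
The equality $\beta(M)=2^g$ holds if and only if $M$ is diffeomorphic
to $S^{d_1}\times\dots\times S^{d_g}$. In particular, $\beta(M)=2^m$ if
and only if $M$ is diffeomorphic to the torus $T^m$.
\end{maintheorem}

The optimal constants in \cite{W} are therefore $D(m)=B(m)=2^m$. The
bound $2^m$ is the one that Gromov \cite{Gromov} suggested for the
total Betti number of manifolds of nonnegative sectional curvature.
The next result has a similar flavor.

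\begin{maintheorem}\label{thm:pi}
Let $M^m\subset\R^n$ be a compact taut submanifold, and let $g_1\le m$
be the number of indices $i$ with $d_i=1$. Then $\pi_1(M)$ is generated
by $b_1(M)$ elements, and $b_1(M)\le g_1$. The center of $\pi_1(M)$ has
index at most $2^{g_1}g_1!$, and the commutator subgroup is finite.
\end{maintheorem}

\begin{corollary}\label{cor:aspherical}
A compact aspherical manifold has a taut embedding in some Euclidean
space if and only if it is diffeomorphic to a torus.
\end{corollary}

The proof of Theorem~\ref{thm:degree} avoids the collisions of
principal curvatures altogether. The oriented spheres tangent to a
hypersurface sweep out a subvariety $\X$ of the Lie quadric. By the
Dupin condition, $\X$ carries $g$ families of quadric cones, and one
cone of each family contains a given generic line of $\X$. We expand
polynomials on $\X$ along this line. Each family imposes a
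divisibility condition on the leading terms. The $g$ conditions
involve coprime linear forms, so they can be counted independently,
and each contributes a factor two.

Counting functions by their leading terms is the principle behind
Newton--Okounkov bodies \cite{KK,LM}. Rational curves are used to
bound vanishing orders and degrees in the theory of Fano varieties
\cite[Chapter~V]{Kollar}. For the equality case we also borrow the
nilpotent approximation of sub-Riemannian geometry \cite{Bel}. It
shows that a hypersurface of maximal degree is holonomic. A different,
inductive description of holonomic Dupin submanifolds is given in
\cite{DFT}. Limits of curvature circles, which enter
Theorem~\ref{thm:pi}, were used in \cite{Ozawa,PT,Gor}. Related results
on fundamental groups of leaves of singular Riemannian foliations
appear in \cite{KR}.

Section~\ref{sec:spheres} introduces $\X$, and Section~\ref{sec:degree}
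proves Theorem~\ref{thm:degree}. Sections~\ref{sec:holonomic}
and~\ref{sec:rigidity} treat the equality case of
Theorem~\ref{thm:betti}. Section~\ref{sec:topology} proves
Theorem~\ref{thm:pi} and the topological consequences. The last
section gives examples and states what remains open.

\section{The variety of tangent spheres}\label{sec:spheres}

\subsection{Analyticity and tubes}\label{sec:tubes}
We use the following result \cite[Theorem~1 and Corollary~1.1]{W}. For
taut submanifolds, the Dupin condition goes back to Pinkall \cite{P86}
and analyticity to Chi \cite{Chi}.

\begin{theorem}[Wiesendorf]\label{thm:W}
A Dupin immersion is real-analytic for a compatible analytic structure
on $M$. An immersion is Dupin if and only if all $L_q$ are Morse--Bott.
A compact embedded submanifold is Dupin if and only if it is taut.
\end{theorem}

The unit normals with fewer than $g$ distinct principal curvatures form
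the zero set of an analytic function, namely the sum of the squared
Vandermonde determinants of all $g$-element subfamilies of the
eigenvalues. Hence $\G_\nu$ is the complement of this nowhere dense
analytic set. By Rellich's theorem \cite[Section~II.6]{Kato}, the
eigenvalues and an orthonormal eigenbasis can be chosen analytically
along any analytic arc. So the $d_i$ are the same, up to order,
throughout $\G_\nu$.

We reduce to hypersurfaces by tubes; see \cite{P86} and
\cite[Section~4.1]{W}. Let $M$ be embedded and Dupin. Enlarging the
ambient space changes neither the $d_i$ nor, by Theorem~\ref{thm:W},
the Dupin condition. We may thus assume that the codimension $c$ is at
least three. Over a relatively compact connected open subset of $M$,
the tube $M_\varepsilon$ of small radius $\varepsilon$ is an embedded
Dupin hypersurface and an analytic $S^{c-1}$-bundle. Its principal
curvatures are $\lambda/(1-\varepsilon\lambda)$, for the eigenvalues
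$\lambda$ of $A_\xi$, and $-1/\varepsilon$, whose leaves are the fibers.
It therefore has $g+1$ generic principal curvatures, with
multiplicities $d_1,\dots,d_g,c-1$. A nondegenerate critical point $p$
of $L_q$ on $M$ with $|p-q|\ne0,\varepsilon$ yields two nondegenerate
critical points on the tube. If $M$ is compact, then the tube over all
of $M$ is taut and $\beta(M_\varepsilon)=2\beta(M)$.

\subsection{Cones over curvature leaves}
From now until Section~\ref{sec:counting}, $f:M^m\to\R^n$ is a Dupin
hypersurface, $n=m+1$, with a unit normal field $\nu$ and $d\nu=-A$. On
the regular set $\G\subset M$ we have local principal curvatures
$\lambda_1,\dots,\lambda_g$ and integrable principal distributions
$E_1,\dots,E_g$.

We use Lie's model of the space of spheres \cite{P85}. Let
$\E=\R\times\R^n\times\R\times\R$, with coordinates $(s,q,t,b)$ and the
quadratic form $Q=|q|^2-t^2-sb$ of signature $(n+1,2)$. We also write
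$Q$ for the associated bilinear form. Put
\[
 P=(1,f,0,|f|^2),\qquad \Theta=(0,\nu,1,2\langle f,\nu\rangle),\qquad
 \iota(w)=(0,w,0,2\langle f,w\rangle)
\]
for $w\in\R^n$. The plane $\ell(p)=\Span(P(p),\Theta(p))$ is totally
isotropic and orthogonal to $\iota(T_pM)$, and $\iota$ is isometric.
The map
\[
 \sigma:M\times\R^2\to\E,\qquad \sigma(p,s,t)=sP(p)+t\Theta(p),
\]
parametrizes the oriented spheres tangent to $M$. On $\G$ set
\[
 r_i=s-\lambda_it,\qquad K_i=\lambda_iP+\Theta,\qquad
 \text{so that }\ \sigma=tK_i+r_iP.
\]
For $X\in E_i$, differentiation at fixed $(s,t)$ gives
\begin{equation}\label{eq:derivatives}
 X\sigma=r_i\,\iota(X),\qquad
 XK_j=X(\lambda_j)P+(\lambda_j-\lambda_i)\,\iota(X).
\end{equation}
By \eqref{eq:D}, $K_i$ is constant along the leaves of $E_i$.

These leaves are pieces of round spheres or affine spaces
\cite[Section~2.1]{W}. The leaf through $p$ has the curvature vector
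\begin{equation}\label{eq:eta}
 \eta_i=\lambda_i\nu+\sum_{j\ne i}
 \frac{(\grad\lambda_i)^{E_j}}{\lambda_i-\lambda_j},
\end{equation}
and it is parametrized, for small $v\in E_i(p)$, by
\[
 \Phi_i(p,v)=f(p)+\delta^{-1}\bigl(v+\tfrac12|v|^2\eta_i\bigr),\qquad
 \delta=1+\tfrac14|\eta_i|^2|v|^2 .
\]
Here we identify $M$ locally with its image. Put
$Z_i=\frac14|\eta_i|^2P+\frac12\iota(\eta_i)+(0,0,0,1)$. Since
$|\Phi_i-f(p)|^2=|v|^2/\delta$, we have
$\delta P(\Phi_i(p,v))=P+\iota(v)+|v|^2Z_i$, and hence
\begin{equation}\label{eq:cone}
 \sigma(\Phi_i(p,v),s,t)=tK_i+\rho\,\bigl(P+\iota(v)+|v|^2Z_i\bigr),
 \qquad \rho=\frac{s-\lambda_it}{\delta}.
\end{equation}
The vectors on the right and $\lambda_i$ are evaluated at $p$. We call
\eqref{eq:cone} the \emph{cone over the leaf}. A direct computation
gives
\begin{equation}\label{eq:lorentz}
 Q(\rho P+\iota(y)+zZ_i)=|y|^2-\rho z\qquad(y\in E_i).
\end{equation}
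Thus $P$ spans along the leaf a Lorentzian space
$V_i=\R P\oplus\iota(E_i)\oplus\R Z_i$, and the cone spans
$\Lambda_i=\R K_i\oplus V_i$.

Let $\X\subset\C P^{n+2}$ be the Zariski closure of the projectivized
image of $\sigma$. It is irreducible, because $\sigma$ is analytic and
$M$ is connected. By \eqref{eq:derivatives}, $\sigma$ is an immersion
where all $r_i\ne0$, so $\dim\X\ge n$. The Hilbert function of $\X$ is
$k\mapsto\dim R_k$, where $R_k$ is the space of functions
$G\circ\sigma$ with $G$ a real form of degree $k$ on $\E$.

Fix $p_0\in\G$. Let $\Scal_k$ be the space of germs along
$\{p_0\}\times\R^2$ of analytic functions $\varphi(p,s,t)$ with the
following property. For every $i$ and every leaf of $E_i$ near $p_0$,
there is a form $G$ of degree $k$ on $\E$, depending on the leaf, such
that $\varphi=G\circ\sigma$ over that leaf. By analyticity, $R_k$
embeds in $\Scal_k$.

\section{The degree bound}\label{sec:degree}

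\subsection{Leading terms}\label{sec:leading}
Choose an analytic chart $x=(x_1,\dots,x_g)\in\bigoplus_iE_i(p_0)$
centered at $p_0$ whose differential there is the identity. Identify
$E_i(p)$ with $E_i(p_0)$ by an analytic orthonormal frame. In this
chart $\Phi_i(x,0)=x$, and the differential of $\Phi_i$ at the origin is
$(x,v)\mapsto x+v$.

Give $x_i$ a weight $w_i\in\{1,2\}$, with at most one weight equal to
$2$, and put $D_\tau x=(\tau^{w_1}x_1,\dots,\tau^{w_g}x_g)$. By Taylor
expansion, the limits
\[
 \Phi_i^0(x,v)=\lim_{\tau\to0}D_\tau^{-1}\Phi_i(D_\tau x,\tau^{w_i}v)
\]
exist locally uniformly with all derivatives. If all weights are $1$,
then $\Phi_i^0(x,v)=x+v$. The other case is needed only in
Section~\ref{sec:holonomic}.

For $0\ne\varphi\in\Scal_k$ there is a unique $N$ for which the
\emph{leading term}
\[
 \lead\varphi=\lim_{\tau\to0}\tau^{-N}\varphi(D_\tau x,s,t)
\]
exists and is nonzero. It is a polynomial in $(x,s,t)$, homogeneous of
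degree $k$ in $(s,t)$. The leading terms of a finite-dimensional space
of germs span a space of the same dimension. When we deal with leading
terms, $r_i$ denotes the linear form $s-\lambda_i(p_0)t$. These $g$
forms are pairwise independent.

Let $\F_{i,e}$ be the space of polynomials in $v\in E_i(p_0)$ spanned by
products of $e$ factors, each of which is $1$, a linear form, or
$|v|^2$. These spaces increase with $e$, exhaust all polynomials, and
are invariant under rescaling $v$. Put
\[
 B_{i,k}=\bigoplus_{e=0}^k t^{k-e}r_i^{\,e}\,\F_{i,e}.
\]

\begin{lemma}\label{lem:leading}
Let $0\ne\varphi\in\Scal_k$ and $F=\lead\varphi$. For every $i$ and $x$,
the polynomial $(v,s,t)\mapsto F(\Phi_i^0(x,v),s,t)$ belongs to
$B_{i,k}$.
\end{lemma}

\begin{proof}
Apply \eqref{eq:cone} at the point $p=D_\tau x$ and to the vector
$\tau^{w_i}v$. It shows that the function
\[
 (v,\rho,t)\longmapsto\tau^{-N}\varphi\bigl(\Phi_i(D_\tau x,\tau^{w_i}v),\,
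 \lambda_i(D_\tau x)t+\delta\rho,\,t\bigr)
\]
is a form of degree $k$ in $t,\rho,\rho v,\rho|v|^2$. It therefore lies
in the space $\bigoplus_et^{k-e}\rho^e\F_{i,e}$, which is
finite-dimensional and independent of $\tau$. As $\tau\to0$ we have
$\delta\to1$, and the function converges to
$F(\Phi_i^0(x,v),\lambda_i(p_0)t+\rho,t)$. The limit lies in the same
space.
\end{proof}

Regard the elements of $B_{i,k}$ as polynomials in $(x_i,s,t)$, and
define
\[
 \Pi_k=\bigcap_{i=1}^g B_{i,k}\otimes\R[x_j:j\ne i],\qquad
 h(k)=\dim\Pi_k .
\]
Then $\bigoplus_k\Pi_k$ is a graded ring. It contains $s$, $t$, the
components of $r_ix_i$, and $r_i|x_i|^2$.

\begin{lemma}\label{lem:hilbert}
We have
\[
 \sum_kh(k)T^k=\frac{(1+T)^g}{(1-T)^{n+1}}.
\]
In particular, $h(1)=m+g+2$ and $h(k)=2^gk^n/n!+O(k^{n-1})$.
\end{lemma}

\begin{proof}
The ring $\bigoplus_e\rho^e\F_{i,e}$ is the coordinate ring of the
quadric cone $\rho z=|y|^2$ in $\R^{d_i+2}$. Its Hilbert series is
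$(1+T)/(1-T)^{d_i+1}$. Choose a complement $C_{i,e}$ of $\F_{i,e-1}$ in
$\F_{i,e}$, where $\F_{i,-1}=0$. Then
\[
 \sum_e\dim C_{i,e}\,T^e=\frac{1+T}{(1-T)^{d_i}},\qquad
 \R[x]=\bigoplus_{e_1,\dots,e_g}C_{1,e_1}\otimes\dots\otimes C_{g,e_g}.
\]
Expand a polynomial in a basis adapted to this decomposition, with
coefficients that are forms of degree $k$ in $(s,t)$. It belongs to
$B_{i,k}\otimes\R[x_j:j\ne i]$ exactly when each coefficient of type
$(e_1,\dots,e_g)$ is divisible by $r_i^{e_i}$. Since the $r_i$ are
pairwise coprime,
\[
 \bigoplus_k\Pi_k=\bigoplus_{e_1,\dots,e_g}
 r_1^{e_1}\cdots r_g^{e_g}\,\R[s,t]\otimes
 C_{1,e_1}\otimes\dots\otimes C_{g,e_g}.
\]
The formula follows from $d_1+\dots+d_g+2=n+1$.
\end{proof}

\begin{proposition}\label{prop:degree}
We have $\dim\Scal_k\le h(k)$ for all $k$. The variety $\X$ has dimension
$n$ and degree at most $2^g$.
\end{proposition}

\begin{proof}
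Take all weights equal to $1$. Lemma~\ref{lem:leading}, applied at the
points with $x_i=0$, shows that all leading terms of $\Scal_k$ lie in
$\Pi_k$. Hence $\dim R_k\le\dim\Scal_k\le h(k)$. Since $\dim\X\ge n$,
comparison of Hilbert polynomials gives both assertions about $\X$.
\end{proof}

\subsection{Counting critical points}\label{sec:counting}
We use B\'ezout's inequality in the following form
\cite[Example~12.3.1]{Fulton}. If an irreducible projective variety is
intersected with several hypersurfaces, the degrees of the irreducible
components of the intersection add up to at most the product of the
degrees of the variety and the hypersurfaces. The intersection need not
have the expected dimension.

\begin{lemma}\label{lem:count}
If the hypersurface $M$ is embedded, every $L_q$ has at most $\deg\X$
nondegenerate critical points.
\end{lemma}

\begin{proof}
Finitely many nondegenerate critical points persist as analytic
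functions $p_a(q)$ of the center. Write $q=f(p_a)+t_a\nu(p_a)$.
Differentiation gives $\grad t_a=\nu(p_a)$. If $t_a=t_b$ on an open set,
then $\nu(p_a)=\nu(p_b)$ and $f(p_a)=f(p_b)$, so $a=b$. For generic $q$,
the points
\[
 \sigma(p_a,1,t_a)=(1,q,t_a,|q|^2-t_a^2)
\]
are therefore distinct. They lie in the fiber over $q$ of the
projection $\X\cap\{s=1\}\to\C^n$. This fiber is finite for generic $q$,
because $\dim\X=n$. So they are isolated points of a linear section of
$\X$, and B\'ezout's inequality applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:degree}]
For (1), the identity theorem allows us to shrink $M$, so we may assume
that a unit normal field exists. The section $\X\cap\{t=0\}$ has
dimension $n-1$. One of its components is the Zariski closure of $P(M)$,
which thus has degree at most $2^g$. The projection
$(s,q,0,b)\mapsto(s,q)$ maps it to the Zariski closure of $f(M)$. This is
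an irreducible hypersurface defined over $\R$, and projection does not
increase the degree.

For (2), suppose that $L_q$ has $N$ nondegenerate critical points. After
perturbing $q$, we may assume that $q$ is none of them. A small tube
over a relatively compact connected neighborhood of these points
carries $2N$ nondegenerate critical points. It has $g+1$ principal
curvatures, so Proposition~\ref{prop:degree} and Lemma~\ref{lem:count}
give $2N\le2^{g+1}$.
\end{proof}

\section{Hypersurfaces of maximal degree are holonomic}
\label{sec:holonomic}

A Dupin hypersurface is \emph{holonomic} if, on $\G$, the
$E_l$-component of $[E_i,E_j]$ vanishes for all distinct $i,j,l$. All
sums of principal distributions are then integrable, and $\G$ is
locally a product of curvature leaves.

\begin{proposition}\label{prop:holonomic}
If a Dupin hypersurface is not holonomic, then
$\deg\X\le(1-5^{-n})2^g$.
\end{proposition}

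Elements of $\Pi_k$ can have degree $2k$ in the variable $x_l$. We show
that a nonzero bracket reduces this to $8k/5$ in some direction. The
following lemma treats the three-dimensional model.

\begin{lemma}\label{lem:heisenberg}
Let $r_1,r_2,r_3$ be pairwise independent linear forms in $(s,t)$, and let
\[
 \partial_1=\partial_x,\qquad\partial_2=\partial_y+x\partial_z,\qquad
 \partial_3=\partial_z .
\]
Let $G\in\R[x,y,z,s,t]$ be homogeneous of degree $k$ in $(s,t)$. Suppose
that $r_i^{\lceil a/2\rceil}$ divides $\partial_i^aG$ for all $a\ge0$ and
$i=1,2,3$. Then $G$ has degree at most $8k/5$ in $z$.
\end{lemma}

\begin{proof}
For a nonzero polynomial $H$ put
\[
 \mu_i(H)=\max\{a-2\ord_{r_i}\partial_i^aH:\partial_i^aH\ne0\},\qquad
 \mu=\mu_1+\mu_2+\tfrac12\mu_3 .
\]
The number $\mu_i(H)$ is the degree of $\exp(\tau\partial_i)H$ when
$\tau$ has degree $1$, $r_i$ has degree $-2$, and $x,y,z$ and a linear
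form independent of $r_i$ have degree $0$. Hence $\mu_i$ is additive on
products. The hypothesis says that $\mu_i(G)\le0$.

Give $x,y,z$ the bidegrees $(1,0),(0,1),(1,1)$. The derivations are
bihomogeneous, so we may assume that $G$ is bihomogeneous. With
$z'=z-xy$, it then has the form $x^py^qH$, where $H$ is a form of some
degree $N$ in $(z,z')$ and of degree $k$ in $(s,t)$. Since $\mu_i(x)$ and
$\mu_i(y)$ are nonnegative, $\mu(H)\le0$. It suffices to prove that every
nonzero form of this kind satisfies
\begin{equation}\label{eq:mu}
 \mu(H)\ge\tfrac54N-2k .
\end{equation}

Rescale the linear forms so that $r_3=r_1-r_2$. The derivations
$\partial_1,\partial_2,\partial_3$ annihilate $z$, $z'$ and $z-z'$,
respectively. Thus $\mu_1(H),\mu_2(H),\mu_3(H)$ are the maxima of $a-2e$
over the terms that occur when $H$ is expanded in the respective bases
\[
 z'^{\,a}z^{N-a}r_1^er_2^{k-e},\qquad
 z^az'^{\,N-a}r_2^er_1^{k-e},\qquad
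 z^a(z-z')^{N-a}r_3^er_1^{k-e}.
\]
For $H_0=r_1z'^{\,2}-r_2z^2$ these maxima are $0,0,1$, so $H_0$ satisfies
\eqref{eq:mu} with equality. Both sides of \eqref{eq:mu} are additive,
and we may therefore assume that $H_0$ does not divide $H$.

The substitution $r_1=z^2$, $r_2=z'^{\,2}$ parametrizes the irreducible
curve $H_0=0$. It turns $H$ into a nonzero binary form of degree $N+2k$.
By the three expansions, this form vanishes at $z=0$, $z'=0$ and $z=z'$
to orders at least
\[
 N-\mu_1(H),\qquad N-\mu_2(H),\qquad\tfrac12\bigl(N-\mu_3(H)\bigr).
\]
Adding them gives $\frac52N-\mu(H)\le N+2k$, which implies
\eqref{eq:mu}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:holonomic}]
Choose $p_0\in\G$ and distinct $i,j,l$ such that $[E_i,E_j]$ has a
nonzero $E_l$-component at $p_0$. Give $x_l$ weight $2$ and the remaining
variables $x'$ weight $1$. Then $\Phi_l^0(x,v)=x+v$, and for $\alpha\ne l$
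\[
 \Phi_\alpha^0(x,v)=x+v+b_\alpha(x',v)+c_\alpha(v),
\]
where $b_\alpha$ is bilinear, $c_\alpha$ is quadratic, and both take
values in $E_l(p_0)$.

For $e\in E_\alpha(p_0)$, the field $X_e(x)=\partial_v\Phi_\alpha(x,0)e$
is a section of $E_\alpha$. The rescaled fields $\tau D_\tau^*X_e$
converge to $X_e^0=e+b_\alpha(x',e)$. Since $\Phi_\alpha(x,\cdot)$ is
tangent to $E_\alpha$, the map $\Phi_\alpha^0(x,\cdot)$ is tangent to the
span of the $X_e^0$. Its $x'$-component is $x'+v$, so
$u\mapsto\Phi_\alpha^0(x,ue)$ is the integral curve of $X^0_e$ through
$x$. For $e\in E_i(p_0)$ and $e'\in E_j(p_0)$, the bracket
$[X_e^0,X_{e'}^0]$ is the constant field $\partial_w$, where $w$ is the
$E_l$-component of $[X_e,X_{e'}](p_0)$. We choose $e,e'$ with $w\ne0$.
The field $\partial_w$ commutes with $X_e^0$ and $X_{e'}^0$.

Let $W$ be the span of the leading terms of $R_k$ for these weights, and
let $F\in W$. Polynomials in $\F_{\alpha,a}$ have degree at most $2a$.
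Lemma~\ref{lem:leading} therefore shows that
\[
 r_i^{\lceil a/2\rceil}\mid(X_e^0)^aF,\qquad
 r_j^{\lceil a/2\rceil}\mid(X_{e'}^0)^aF,\qquad
 r_l^{\lceil a/2\rceil}\mid\partial_w^aF
\]
for all $a$. Starting at any point, follow the flows of $X_{e'}^0$,
$X_e^0$ and $\partial_w$, in this order, for times $y$, $x$ and $z$. The
resulting polynomial map relates $\partial_1,\partial_2,\partial_3$ to
$X_e^0,X_{e'}^0,\partial_w$. Lemma~\ref{lem:heisenberg} gives
\begin{equation}\label{eq:loss}
 \partial_w^aF=0\qquad\text{for }a>8k/5 .
\end{equation}

Let $W'$ be spanned by the parts of highest degree in $x_l$ of the
elements of $W$. Then $\dim W'=\dim W=\dim R_k$, and \eqref{eq:loss}
holds on $W'$. The highest part of $F$ is a limit
$\lim_{\tau\to0}\tau^NF(x',x_l/\tau,s,t)$. Conjugating $\Phi^0_\alpha$ by
this rescaling multiplies $b_\alpha+c_\alpha$ by $\tau$. The limit
argument of Lemma~\ref{lem:leading} thus shows that $W'\subset\Pi_k$.

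Put $k'=\lfloor4k/5\rfloor+1$. Every nonzero element of the subspace
$(r_l|x_l|^2)^{k'}\Pi_{k-k'}\subset\Pi_k$ has degree at least $2k'>8k/5$
in the direction $w$. So this subspace meets $W'$ trivially, and
$\dim R_k\le h(k)-h(k-k')$. Now let $k\to\infty$ and use
Lemma~\ref{lem:hilbert}.
\end{proof}

\section{Rigidity}\label{sec:rigidity}

\subsection{The local model}
Suppose that the hypersurface is holonomic and $g\ge2$. Choose a product
neighborhood $U=U_1\times\dots\times U_g$ of $p_0\in\G$, where $U_i$ is a
piece of the leaf of $E_i$ through $p_0$. Let $V_i$ be the Lorentzian
space \eqref{eq:lorentz} of this leaf, and let $N_i:U_i\to V_i$ be the
restriction of $P$. We show that $\sigma$ factors through the product of
the light cones of the $V_i$.

\begin{lemma}\label{lem:model}
There are positive analytic functions $h_i$ on $U$ such that the map
\[
 \zeta=(\zeta_1,\dots,\zeta_g):U\times\R^2\to V_1\oplus\dots\oplus V_g,
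 \qquad\zeta_i=h_ir_iN_i(x_i),
\]
has the following properties.
\begin{enumerate}
\item $Q(d\sigma,d\sigma)=\sum_iQ(d\zeta_i,d\zeta_i)$.
\item The values of $\zeta$ span a subspace $\U$ of codimension $g-2$,
and $\sigma=\pi\circ\zeta$ for a linear map $\pi:\U\to\E$.
\item If all $r_i\ne0$ at $(p_0,s,t)$, the $g$ quadratic forms $Q(u_i)$
on $\U$ have independent differentials at $u=\zeta(p_0,s,t)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $i\ne j$, and let $X,X'$ be vector fields on $U_i$, lifted to $U$.
They commute with the fields on $U_j$, so $XK_j$ is constant along the
leaves of $E_j$. By \eqref{eq:derivatives}, so is
\[
 Q(XK_j,X'K_j)=(\lambda_j-\lambda_i)^2\langle X,X'\rangle .
\]
Hence the metric on $E_i$ equals $h_i^2$ times the metric of $U_i$, for a
positive function $h_i$ equal to $1$ on $U_i$. Moreover,
\begin{equation}\label{eq:lame}
 (\lambda_j-\lambda_i)h_i\ \text{ is constant along the leaves of }E_j .
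\end{equation}
Both sides of (1) now equal $\sum_ir_i^2\langle\cdot,\cdot\rangle|_{E_i}$.

We claim that the components of $\zeta_i$ belong to $\Scal_1$. First
consider a leaf of $E_j$ with $j\ne i$. Differentiating the subspace
$\Lambda_j$ in the direction $X\neq0$ gives a linear map
$D:\Lambda_j\to\E/\Lambda_j$ that is constant along this leaf. By
\eqref{eq:derivatives},
\[
 D\sigma=r_i\,\iota(X),\qquad DK_j=(\lambda_j-\lambda_i)\,\iota(X)
 \pmod{\Lambda_j}.
\]
The vector $\iota(X)$ is not null, and it is orthogonal both to $P$ and
to $\Lambda_j\cap P^\perp=\ell+\iota(E_j)$. So $\iota(X)\notin\Lambda_j$,
and $DK_j$ is a nonzero constant along the leaf. It follows that
$r_i/(\lambda_j-\lambda_i)$ is a linear function of $\sigma$ on the cone
over the leaf. By \eqref{eq:lame}, so is $\zeta_i$.

Next consider the leaves of $E_i$. For a field $Y$ on $U_j$, equations
\eqref{eq:derivatives} and \eqref{eq:lame} give
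\[
 Y\Bigl(\frac P{h_i}\Bigr)=\frac{YK_i}{(\lambda_i-\lambda_j)h_i}.
\]
The vector $YK_i$ is constant along each leaf of $E_i$ and orthogonal to
$P$ at all of its points. Thus the scalar product of the values of
$P/h_i$ at two points of one leaf does not change when the other
variables move. Since these values span a nondegenerate space, each leaf
has a linear isometry $I$ onto $V_i$ with $I(P/h_i)=N_i(x_i)$. On the cone
over the leaf,
\[
 \zeta_i=I(r_iP)=I(\sigma-tK_i).
\]
As $t$ is a coordinate of $\sigma$, this is linear in $\sigma$. The claim
follows.

Use $v\mapsto\Phi_i(p_0,v)$ as the coordinate $x_i$ on $U_i$, and write
$\zeta_i=\rho_iP+\iota(y_i)+z_iZ_i$ with $P$, $\iota$ and $Z_i$ taken at
$p_0$. With all weights equal to $1$, the leading terms of
$\rho_i,y_i,z_i$ are $r_i$, $r_ix_i$ and $r_i|x_i|^2$. Hence
$\rho_1,\rho_2$, the components of all $y_i$, and all $z_i$ are $m+g+2$
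independent functions. By Proposition~\ref{prop:degree} and
Lemma~\ref{lem:hilbert}, they form a basis of $\Scal_1$. They are
therefore linear coordinates on $\U$, and the components of $\sigma$ are
linear combinations of them. Since $\dim\bigoplus V_i=m+2g$, this proves
(2). At the point in (3) we have $y_i=z_i=0$ and $\rho_i\ne0$. By
\eqref{eq:lorentz}, the differentials are $-\rho_i\,dz_i$, which are
independent.
\end{proof}

\subsection{Passage to the compact hypersurface}

\begin{proposition}\label{prop:product}
Let $M$ be a compact embedded Dupin hypersurface with $g\ge2$ and
$\beta(M)=2^g$. Then there is an analytic diffeomorphism
$\Gamma:S^{d_1}\times\dots\times S^{d_g}\to M$ that, on some open set,
carries the tangent spaces of the factors to the principal
distributions.
\end{proposition}

\begin{proof}
The Morse inequalities, Lemma~\ref{lem:count} and
Proposition~\ref{prop:degree} give $\deg\X=2^g$. By
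Proposition~\ref{prop:holonomic}, $M$ is holonomic, so
Lemma~\ref{lem:model} applies.

Let $\Y\subset P(\U\otimes\C)=\C P^{n+g}$ be the intersection of the $g$
quadrics $Q(u_i)=0$. By Lemma~\ref{lem:model}(3), the image of $\zeta$
lies in an irreducible component $\Y_0$ of dimension $n$. The linear
projection $\pi$ maps $\Y_0$ dominantly to $\X$, with some degree
$\kappa\ge1$. Pull back $n$ generic hyperplanes by $\pi$. Their
intersection with $\Y_0$ contains $\kappa2^g$ isolated points outside the
center of $\pi$, and also all points of $\Y_0$ in the center. On the
other hand, the degrees of the components of $\Y$ add up to at most
$2^g$. B\'ezout's inequality leaves only one possibility:
\begin{equation}\label{eq:birational}
 \Y=\Y_0,\qquad\Y\text{ misses the center of }\pi,\qquad
 \pi:\Y\to\X\text{ is birational}.
\end{equation}

Let $S_i\cong S^{d_i}$ be the sphere of real null lines in $V_i$, and put
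$\Sph=S_1\times\dots\times S_g$. The maps $N_i$ identify $U$ with an open
subset of $\Sph$. For $x\in\Sph$ define
\[
 \tilde\ell(x)=\U\cap(x_1\oplus\dots\oplus x_g).
\]
This space has dimension at least two and lies in the cone over $\Y$. By
\eqref{eq:birational}, $\pi$ maps it injectively to a totally isotropic
subspace of $\E$. Such subspaces have dimension at most two. Thus
$\tilde\ell$ is an analytic vector bundle of rank two over $\Sph$.

The map $p\mapsto\ell(p)$ embeds $M$ as a closed analytic submanifold of
the Grassmannian of planes in $\E$, and $\pi\tilde\ell=\ell$ over $U$. By
the identity theorem, there is an analytic map $\Gamma:\Sph\to M$ with
$\pi\tilde\ell=\ell\circ\Gamma$. It is the identity on $U$.

Outside a proper subvariety $\X'$, every point of $\X$ has exactly one
preimage $[u]\in\Y$, and all components $u_i$ of this preimage are
nonzero. Choose $p\in U$ such that the line $P(\ell(p))$ is not contained
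in $\X'$. Every $x\in\Gamma^{-1}(p)$ is then determined by one such
preimage, through $x_i=\R u_i$. So $p$ is a regular value with a single
preimage, and $\Gamma$ has degree one modulo two. It is therefore
surjective on $\Z_2$-homology. Since $\beta(\Sph)=2^g=\beta(M)$, it is
also injective on $\Z_2$-homology.

Fix $x\in\Sph$. Suppose that the component $u_i$ vanishes on all of
$\tilde\ell(x)$. Then $\tilde\ell(x)$ does not change when $x_i$ varies,
so $\Gamma$ collapses a factor sphere to a point. This contradicts
injectivity on homology. Hence $\tilde\ell$ has a local section $u$ near
$x$ with all $u_i\ne0$. The identity of Lemma~\ref{lem:model}(1) extends
analytically to the total space of $\tilde\ell$. For $0\ne w\in T_x\Sph$
it gives
\[
 Q\bigl(\pi\,du(w)\bigr)=\sum_iQ\bigl(du_i(w)\bigr)>0,
\]
because each summand is nonnegative and vanishes only if $w$ has no
$S_i$-component. If $d\Gamma(w)$ were zero, then $\pi\,du(w)$ would lie in
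the isotropic plane $\ell(\Gamma(x))$. So $\Gamma$ is a local
diffeomorphism. It is a covering with one sheet, and hence a
diffeomorphism.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:betti}]
A taut submanifold is Dupin, so the inequality follows from
Theorem~\ref{thm:degree}(2). A product of $g$ spheres has $\beta=2^g$.

Conversely, let $\beta(M)=2^g$. The tube $M_\varepsilon$ of
Section~\ref{sec:tubes} has $g+1$ principal curvatures and total Betti
number $2^{g+1}$. Proposition~\ref{prop:product} gives an analytic
diffeomorphism
\[
 \Gamma:S^{c-1}\times S^{d_1}\times\dots\times S^{d_g}\to M_\varepsilon .
\]
Its composition with the bundle projection $M_\varepsilon\to M$ has zero
derivative along the first factor on an open set, and hence everywhere.
This composition therefore induces a surjective submersion
$S^{d_1}\times\dots\times S^{d_g}\to M$. Its fibers are discrete by
dimension, and connected because the fibers of the tube are connected.
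Thus it is a diffeomorphism. Finally, $\beta(M)=2^m$ forces $g=m$ and
$d_i=1$ for all $i$.
\end{proof}

\section{The fundamental group and topological consequences}
\label{sec:topology}

\begin{proof}[Proof of Theorem~\ref{thm:pi}]
Passing to the tube in codimension $c\ge3$ changes neither $\pi_1$ nor
$g_1$. So we may assume that $M$ is a hypersurface.

Let $p\in\G$, and let $\lambda$ be a simple principal curvature at $p$,
with unit principal vector $e$ and curvature vector $\eta$ as in
\eqref{eq:eta}. The leaf through $p$ is an arc of a line or a circle.
Since $M$ is closed and analytic, it contains the whole line or circle.
Compactness excludes a line. With $z=\eta/|\eta|^2$, we obtain the loop
\begin{equation}\label{eq:circle}
 \theta\longmapsto p+|z|\sin\theta\;e+(1-\cos\theta)\,z,
 \qquad0\le\theta\le2\pi,
\end{equation}
in $M$, and $|z|$ is bounded by the diameter of $M$. Let
$\Omega(p)\subset\pi_1(M,p)$ consist of the classes of these loops, for
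all simple principal curvatures and both signs of $e$. This set is a
union of at most $g_1$ sets $\{\gamma,\gamma^{-1}\}$.

We first show that change of base point along any path from $p\in\G$ to
$p'\in\G$ carries $\Omega(p)$ onto $\Omega(p')$. The path is homotopic to
a broken geodesic with vertices in $\G$, so we may assume that it is
analytic. It then leaves $\G$ at only finitely many times. By Rellich's
theorem, there are analytic eigenvalues $\kappa_a$ and orthonormal
eigenvectors $e_a$ along the path. Let $(\lambda,e)$ be one of these pairs
that is simple at $p$. It is simple at all regular times, and at these
times \eqref{eq:eta} reads
\[
 \eta=\lambda\nu+\sum_{e_a\ne e}
 \frac{\langle(\nabla_{e_a}A)e,e\rangle}{\lambda-\kappa_a}\,e_a .
\]
Thus $z$ is a meromorphic function of time. Being bounded, it extends
analytically over the exceptional times. The loops \eqref{eq:circle} form
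a continuous family in $M$, based along the path; constant loops are
allowed at the exceptional times. This proves the assertion. In
particular, $\Omega=\Omega(p)$ is invariant under conjugation.

Next we show that $b_1(M)$ elements of $\Omega$ generate $\pi_1(M,p)$. For
generic $q$, the function $L_q$ is Morse and all its critical points lie
in $\G$. Its critical values are distinct, by the argument of
Lemma~\ref{lem:count}. By tautness it has one minimum and $b_1(M)$
critical points of index one. In particular, its sublevel sets are
connected. At a critical point $p'$ of index one, write $q=p'+t\nu$ with
$t>0$, choosing the sign of $\nu$ accordingly. Exactly one principal
curvature $\lambda$ exceeds $1/t$, and it is simple. Its circle lies on
the curvature sphere of radius $1/\lambda<t$, which touches the sphere of
radius $t$ about $q$ from the inside at $p'$. So $L_q$ has a unique
maximum on the circle, at $p'$, and this maximum is nondegenerate. An arc
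of the circle is therefore the core of the $1$-handle at $p'$, and the
rest of the circle lies in the preceding sublevel set. Consequently the
$b_1(M)$ circles, joined to $p$ by suitable paths, generate $\pi_1(M,p)$.
Their classes belong to $\Omega$ by the previous paragraph.

Since $\Omega$ generates, $b_1(M)\le g_1$. The group $\pi_1(M,p)$ acts on
$\Omega$ by conjugation, and the kernel of this action is the center. The
action commutes with inversion, so its image has order at most
$2^{g_1}g_1!$. By Schur's theorem \cite[10.1.4]{Rob}, a group whose center
has finite index has a finite commutator subgroup.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:aspherical}]
A product of round circles is taut. Conversely, let $M^m$ be aspherical
and taut. Its fundamental group is torsion-free, so it is abelian by
Theorem~\ref{thm:pi}. Hence $M$ is homotopy equivalent to $T^m$, and
$\beta(M)=2^m$. By Theorem~\ref{thm:betti}, $M$ is diffeomorphic to $T^m$.
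\end{proof}

Thus no exotic torus has a taut embedding, and neither does any compact
flat manifold or nilmanifold other than a torus. The bound on critical
points also applies without compactness.

\begin{corollary}\label{cor:cells}
A properly embedded Dupin submanifold of $\R^n$ has the homotopy type of
a CW complex with at most $2^g$ cells. In particular, its total Betti
number over every field is at most $2^g$.
\end{corollary}

\begin{proof}
For generic $q$, the function $L_q$ is a proper Morse function that is
bounded below. Apply Theorem~\ref{thm:degree}(2).
\end{proof}

\section{Examples and scope}\label{sec:examples}

A product of round spheres
$S^{d_1}\times\dots\times S^{d_g}\subset\R^{m+g}$ is taut, and a generic
shape operator has $g$ distinct eigenvalues. Iterated tubes, as in
\cite[Proposition~8.1]{W}, show that the bounds are also sharp for
hypersurfaces.

\begin{proposition}\label{prop:sharp}
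For all positive integers $d_1,\dots,d_g$, there is a compact taut
hypersurface with these generic multiplicities and with $\beta=2^g$, on
which no nonzero polynomial of degree less than $2^g$ vanishes.
\end{proposition}

\begin{proof}
Let $M_1\subset\R^{d_1+1}$ be a round sphere centered at the origin. Given
$M_j$, add $d_{j+1}$ coordinates to its ambient space and let $M_{j+1}$ be
a small tube about $M_j$. Each step preserves tautness, doubles $\beta$,
and adds a principal curvature of multiplicity $d_{j+1}$. By induction,
the first coordinate axis meets $M_g$ orthogonally in $2^g$ points. All
nearby lines therefore meet $M_g$ in at least $2^g$ points. A polynomial
of smaller degree that vanishes on $M_g$ vanishes on these lines, and
hence identically.
\end{proof}

Cartan's isoparametric hypersurface $S^3/Q_8\subset S^4$, projected
stereographically, is not holonomic and has $g=3$ and $\beta=6$. It also
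shows that the fundamental group in Theorem~\ref{thm:pi} need not be
abelian. For a principal orbit of the isotropy representation of a
symmetric space, the inequality of Theorem~\ref{thm:betti} becomes the
elementary fact that a central arrangement of $g$ hyperplanes has at most
$2^g$ chambers. In that case every chamber is visible in a single normal
space. For a general taut submanifold this fails, as the hypersurfaces
of Proposition~\ref{prop:sharp} show for $g\ge3$.

We do not claim that the index bound in Theorem~\ref{thm:pi} is optimal.
The degree of $\X$ also does not record the indices of critical points.
We therefore do not obtain the finer inequalities
$b_j(M)\le\binom mj$ in general, although Theorem~\ref{thm:pi} and
Poincar\'e duality give them for $j=1$ and $j=m-1$. We leave open whether
they hold for all $j$, and whether simply connected taut submanifolds are
rationally elliptic.

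\begin{thebibliography}{99}

\bibitem{Bel} A.~Bella\"iche, \emph{The tangent space in sub-Riemannian
geometry}, in: Sub-Riemannian Geometry, Progr. Math. 144, Birkh\"auser,
1996, 1--78.

\bibitem{Cecil} T.~E.~Cecil, \emph{Taut and Dupin submanifolds (updated
version)}, arXiv:2609.12152.

\bibitem{CCJ} T.~E.~Cecil, Q.-S.~Chi and G.~R.~Jensen, \emph{On Kuiper's
question whether taut submanifolds are algebraic}, Pacific J. Math. 234
(2008), 229--247.

\bibitem{Chi} Q.-S.~Chi, \emph{Taut submanifolds are algebraic},
arXiv:1102.1704.

\bibitem{DFT} M.~Dajczer, L.~A.~Florit and R.~Tojeiro, \emph{Reducibility
of Dupin submanifolds}, Illinois J. Math. 49 (2005), 759--791.

\bibitem{Fulton} W.~Fulton, \emph{Intersection Theory}, 2nd ed., Springer,
1998.

\bibitem{Gor} C.~Gorodski, \emph{Taut submanifolds}, arXiv:math/0606347.

\bibitem{Gromov} M.~Gromov, \emph{Curvature, diameter and Betti numbers},
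Comment. Math. Helv. 56 (1981), 179--195.

\bibitem{Hebda} J.~J.~Hebda, \emph{The possible cohomology of certain
types of taut submanifolds}, Nagoya Math. J. 111 (1988), 85--97.

\bibitem{Kato} T.~Kato, \emph{Perturbation Theory for Linear Operators},
2nd ed., Springer, 1976.

\bibitem{KK} K.~Kaveh and A.~G.~Khovanskii, \emph{Newton--Okounkov bodies,
semigroups of integral points, graded algebras and intersection theory},
Ann. of Math. 176 (2012), 925--978.

\bibitem{KR} E.~Khalili Samani and M.~Radeschi, \emph{On the topology of
leaves of singular Riemannian foliations}, arXiv:2203.15910.

\bibitem{Kollar} J.~Koll\'ar, \emph{Rational Curves on Algebraic
Varieties}, Springer, 1996.

\bibitem{LM} R.~Lazarsfeld and M.~Musta\c{t}\u{a}, \emph{Convex bodies
associated to linear series}, Ann. Sci. \'Ec. Norm. Sup\'er. 42 (2009),
783--835.

\bibitem{Ozawa} T.~Ozawa, \emph{On critical sets of distance functions to
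a taut submanifold}, Math. Ann. 276 (1986), 91--96.

\bibitem{P85} U.~Pinkall, \emph{Dupin hypersurfaces}, Math. Ann. 270
(1985), 427--440.

\bibitem{P86} U.~Pinkall, \emph{Curvature properties of taut
submanifolds}, Geom. Dedicata 20 (1986), 79--83.

\bibitem{PT} U.~Pinkall and G.~Thorbergsson, \emph{Taut $3$-manifolds},
Topology 28 (1989), 389--401.

\bibitem{Rob} D.~J.~S.~Robinson, \emph{A Course in the Theory of Groups},
2nd ed., Springer, 1996.

\bibitem{Th83} G.~Thorbergsson, \emph{Dupin hypersurfaces}, Bull. London
Math. Soc. 15 (1983), 493--498.

\bibitem{Th88} G.~Thorbergsson, \emph{Homogeneous spaces without taut
embeddings}, Duke Math. J. 57 (1988), 347--355.

\bibitem{W} S.~Wiesendorf, \emph{Analyticity and tautness of smooth Dupin
submanifolds}, arXiv:2610.04679.

\end{thebibliography}
\end{document}
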